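# Detection boundary for sparse high-dimensional means under arbitrary unknown correlation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider testing for sparse and faint means from a single Gaussian vector of $z$-scores whose correlation matrix is unknown and unstructured. We determine the minimax detection boundary, with its exact constant, for every strength of dependence from independence to arbitrary correlation. The boundary has three phases: a Higher Criticism phase, a Bonferroni plateau, and a strongly dependent phase with a new curve. One test has vanishing size under every correlation matrix and attains the boundary in all three phases, without knowing the sparsity, the signal strength or the dependence. In particular, it attains the Ingster–Donoho–Jin boundary whenever the dependence happens to be weak. The main tool is an inequality showing that the gaps between the squared order statistics of any standardized Gaussian vector are, to leading order, no larger than under independence. Outside the Higher Criticism phase, the results extend to sample means of sub-Gaussian data.

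*Keywords:* Detection boundary, Gaussian order statistics, Higher Criticism, sparse signal, strong dependence, thresholding.

## 1. Introduction

Let $X=(X_1,\dots,X_p)^T$ be generated from the model

$$X=\mu+W,\qquad W\sim N(0,\Sigma),\tag{1.1}$$

where $\Sigma$ is an unknown correlation matrix. The standardized sample means of a Gaussian sample have this form. A test that combines marginal $z$-scores or $p$-values sees only $X$, and nothing else is available when only summary statistics are released. The hypotheses are

$$H_0:\mu=0\quad\text{vs}\quad H_1:\text{ a random fraction }p^{-\beta}\text{ of the }\mu_j\text{ are nonzero, with }|\mu_j|\ge\sqrt{2r\log p},\tag{1.2}$$

where $\beta\in(1/2,1)$ and $r>0$.

For $\Sigma=I_p$, Ingster (1997) found the detection boundary $r=\varrho^*(\beta)$, and Donoho and Jin (2004) showed that the Higher Criticism (HC) test attains it. The Bonferroni test has the boundary $r=\varrho_B(\beta)$. These are

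$$\varrho_B(\beta)=(1-\sqrt{1-\beta})^2,\qquad \varrho^*(\beta)=\begin{cases}\beta-1/2,&\beta\le3/4,\\ \varrho_B(\beta),&\beta>3/4.\end{cases}$$

Zhong, Chen and Xu (2013) proved that HC and two other thresholding tests based on the sample means retain the boundary $\varrho^*$ under stationarity and mixing, and they left the optimal boundary under dependence as an open problem. Qiu (2025) gives further distribution theory under mixing. If $\Sigma$ is known, or is structured and can be estimated from replicates, transforming the data improves the power [Hall and Jin (2010); Cai, Liu and Xia (2014); Chen, Li and Zhong (2019)].

Less is known for strong dependence. Hall and Jin (2008) studied stationary processes with range of dependence $p^\kappa$. They found the boundary of HC when its critical value is adjusted to $\kappa$, and showed that the Bonferroni test retains $\varrho_B$ for ranges up to order $p^\beta$. Kotekal and Gao (2021) obtained minimax rates for equicorrelated and grouped noise. Among tests designed for unknown $\Sigma$, the Cauchy combination test of Liu and Xie (2020) attains $\varrho^*$ for $\beta>3/4$ under banded correlation. Jin, Ke and Wang (2026) bound the size of maximum and hybrid tests under general $\Sigma$, and note that HC is hard to analyze in that setting. These works leave two questions. What is the best that any test can do when $\Sigma$ is unknown and unstructured? Can a test be valid under every $\Sigma$ and still match HC under weak dependence?

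This paper answers both questions for model (1.1). We measure dependence by the exponent $\kappa\in[0,1]$ in the bound $\|\Sigma\|_F^2\le p^{1+\kappa}$, so that $\kappa=1$ imposes no restriction. The minimax detection boundary is

$$\varrho(\beta,\kappa)=\min\{\varrho^*(\beta)+\kappa/2,\ \varrho_B(\beta)\}\qquad\text{for }\kappa\le\beta.\tag{1.3}$$

For $\kappa>\beta$, it is the unique solution $r=\varrho(\beta,\kappa)$ of

$$r+2\sqrt{r\,\bigl(1-2\beta+r+2\sqrt{r(1-\kappa)}\bigr)_+}=\beta .\tag{1.4}$$

For completely arbitrary correlation this gives

$$\varrho(\beta,1)=\frac{3\beta-2+2\sqrt{3\beta^2-3\beta+1}}{3}.\tag{1.5}$$

One test attains $\varrho(\beta,\kappa)$ for all $(\beta,\kappa)$, and its size tends to zero uniformly over all correlation matrices. The two terms of (1.3) correspond to the upper bounds that Hall and Jin (2008) obtained for two separate tests in their setting. To our knowledge, the lower bounds for $\kappa>0$, the adaptation to unknown dependence and the whole phase (1.4) are new.

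Section 2 studies threshold counts and order statistics under arbitrary correlation. Section 3 defines the test and states the detection boundary. Section 4 compares it with existing tests, Section 5 treats sub-Gaussian data, and Section 6 contains a discussion. Proofs are in the Appendix.

## 2. Thresholding statistics under arbitrary correlation

Write $L=\log p$ and $\pi(t)=P(|N(0,1)|\ge t)$. We use the following conditions.

**(C.1)** $W\sim N(0,\Sigma)$ for a correlation matrix $\Sigma$, possibly singular, and $W$ is independent of $\mu$.

**(C.2)** Under $H_1$, the $\mu_j$ are i.i.d. from $(1-\varepsilon)\delta_0+\varepsilon\nu$. Here $\varepsilon=p^{-\beta}$, and $\nu$ is any probability distribution on $\{t:|t|\ge\tau\}$ with $\tau=\sqrt{2rL}$.

**(C.3)** $\|\Sigma\|_F^2=\sum_{j,l}\Sigma_{jl}^2\le p^{1+\kappa}$.

Both $\Sigma$ and $\nu$ may depend on $p$. Condition (C.2) is the usual rare and weak model, with signs and magnitudes allowed to vary. Condition (C.3) enters only the power analysis, and the test does not use $\kappa$. It holds for every $\kappa>0$ and large $p$ when the correlations are absolutely summable. We write $P_{0,\Sigma}$ and $P_{\nu,\Sigma}$ for the laws of $X$ under $H_0$ and $H_1$.

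For $v\in\mathbb R^p$, let $T_v(t)=\#\{j:|v_j|\ge t\}$ be the count at a single threshold $t$.

**Proposition 1.** *Under (C.1), for all $t\ge0$ and $\delta>0$,*

$$\operatorname{Var}T_W(t)\le\|\Sigma\|_F^2\,\pi(t),\qquad E(\|W\|^2-p)^2=2\|\Sigma\|_F^2,$$

$$P\bigl(\bigl|\|W\|^2-p\bigr|\le\delta\|\Sigma\|_F\bigr)\le C\delta^{1/2},$$

*where $C$ is an absolute constant.*

Thus $\|\Sigma\|_F$ controls the fluctuation of every count. The single number $|\|W\|^2-p|$ need not estimate $\|\Sigma\|_F$ consistently, but with high probability it is within a logarithmic factor of it. This is enough to normalize HC. The role of the mean squared correlation, and its link with the dispersion of the $z$-scores, was pointed out by Efron (2007, 2010).

Under strong dependence a single count is too variable to be useful, so we compare counts at different thresholds. Let $|v|_{(1)}\ge\dots\ge|v|_{(p)}$ be the ordered $|v_j|$, and put $|v|_{(l)}=0$ for $l>p$. Define the *spacing statistic*

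$$\mathcal S(v)=\max_{1\le k\le l\le p+1}\Bigl\{|v|_{(k)}^2-|v|_{(l)}^2-2\log(l/k)\Bigr\}.\tag{2.1}$$

**Theorem 1.** *There is an absolute constant $C$ such that, for all large $p$ and every correlation matrix $\Sigma$,*

$$P\bigl\{\mathcal S(W)>C\sqrt{L\log L}\bigr\}\le C/L .$$

Under independence, $|W|_{(k)}^2-|W|_{(l)}^2=2\log(l/k)+o_P(L)$. Theorem 1 says that no correlation structure can widen these gaps to leading order. In terms of the ordered two-sided $p$-values, it gives

$$P_{(k)}/k\ \ge\ p^{-o(1)}\,P_{(l)}/l\qquad\text{simultaneously for all }k\le l .$$

The test of Simes (1986) compares each $P_{(k)}/k$ with $1/p$, which corresponds to $l=p+1$. The other values of $l$ produce the phase (1.4).

Normal marginals alone do not imply Theorem 1. Fix $0<y<x<1$ and let $A=\{t:y\le|t|/\sqrt{2L}<x\}$. With probability $P(N(0,1)\in A)$, draw all coordinates independently from the normal law conditioned on $A$. Otherwise draw them conditioned on $A^c$. The marginals are normal, yet with high probability the sample has a gap across $A$ and points beyond it.

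The closest result that we know is that of Chatterjee, Dembo and Ding (2013), who study level sets of a general Gaussian field at fixed fractions of its maximum. Our proof uses a first-passage argument of the kind familiar from branching Brownian motion [Bramson (1978)].

## 3. Adaptive test and detection boundary

Proposition 1 suggests the self-normalized HC statistic

$$\mathcal H(X)=\max_{t=1,2,\dots,\lfloor\sqrt{2L}\rfloor}\ \frac{T_X(t)-p\,\pi(t)}{\pi(t)^{1/2}\,\bigl|\|X\|^2-p\bigr|}.$$

Let $\psi$ be the test that rejects $H_0$ if

$$\mathcal S(X)>L^{2/3}\qquad\text{or}\qquad\mathcal H(X)>L^2.\tag{3.1}$$

It can be computed in $O(p\log p)$ operations by sorting.

**Theorem 2.** *There is an absolute constant $C$ such that $P_{0,\Sigma}(\psi=1)\le CL^{-1/2}$ for all large $p$ and every correlation matrix $\Sigma$.*

To describe the power, put

$$a=\sqrt r,\qquad u=\sqrt{1-\kappa},\qquad\gamma_0=1-\beta+r+2au.\tag{3.2}$$

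Equation (1.4) then reads $r+2a\sqrt{(\gamma_0-\beta)_+}=\beta$. Its left side is continuous and strictly increasing in $r$, vanishes at $r=0$, and exceeds $\beta$ at $r=\beta$. Hence it has a unique solution, the solution is less than $\beta$, and $\gamma_0>\beta$ there. At $\kappa=\beta$ the solution is $\varrho_B(\beta)$, so (1.3) and (1.4) join continuously. At $\kappa=1$ the equation reduces to $3r^2+(4-6\beta)r-\beta^2=0$, which gives (1.5).

**Theorem 3.** *Fix $\beta\in(1/2,1)$, $\kappa\in[0,1]$ and $r>0$, and assume (C.1)–(C.2). Suprema over $\Sigma$ are taken over the matrices satisfying (C.3).*

*(i) If $r>\varrho(\beta,\kappa)$, then*

$$\sup_{\Sigma,\nu}\bigl\{P_{0,\Sigma}(\psi=1)+P_{\nu,\Sigma}(\psi=0)\bigr\}\to0 .$$

*(ii) If $r<\varrho(\beta,\kappa)$, then for $\nu=\delta_\tau$ and every sequence of tests $\varphi$,*

$$\liminf_{p\to\infty}\ \sup_\Sigma\bigl\{P_{0,\Sigma}(\varphi=1)+P_{\nu,\Sigma}(\varphi=0)\bigr\}\ge1 .$$

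*Part (ii) remains true if $\Sigma$ is restricted to be block diagonal up to a permutation, with blocks of size at most $p^\kappa$ and common within-block correlation $1-\sigma^2$. Here $\sigma\in(0,1)$ is a suitable constant depending only on $(\beta,\kappa,r)$.*

The least favorable matrices therefore have smallest eigenvalue bounded away from zero. The same boundary results if (C.3) is replaced by $\|\Sigma\|_{op}\le p^\kappa$ or by $\max_j\sum_l|\Sigma_{jl}|\le p^\kappa$, since each of these classes contains the block matrices and is contained in (C.3).

Equation (1.4) arises as follows, with levels measured in units of $\sqrt{2L}$. Under (C.3), about $p^\kappa$ noise coordinates reach level $u$. If $\kappa>\beta$, some of them receive a signal and move to level $u+a$. By Theorem 1, this can pass for noise only if at least $p^{\gamma_0-y^2}$ coordinates exceed each lower level $y$. For $y<\sqrt{\gamma_0-\beta}$, these coordinates are numerous enough to receive signals themselves. Their signals move to level $y+a$, and violate Theorem 1 when $r+2ay>\beta$. Part (ii) shows that this two-step argument cannot be improved.

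## 4. Power comparison

Let $\kappa_0(\beta)=2\{\varrho_B(\beta)-\varrho^*(\beta)\}$. This is less than $0.18$, and it is zero for $\beta\ge3/4$. Theorem 3 exhibits three phases.

For $\kappa<\kappa_0(\beta)$, the boundary is $\beta-(1-\kappa)/2$ and is attained by $\mathcal H$. Letting $\kappa\downarrow0$ shows that $\psi$ attains $\varrho^*(\beta)$ whenever $\|\Sigma\|_F^2=p^{1+o(1)}$. Validity under all correlation matrices thus costs nothing in the detection boundary under weak dependence, and no stationarity or mixing is needed.

For $\kappa_0(\beta)\le\kappa\le\beta$, the boundary equals $\varrho_B(\beta)$. In this range no test has a better worst-case boundary than the Bonferroni test.

For $\kappa>\beta$, the boundary increases strictly with $\kappa$ and is attained by $\mathcal S$. Under arbitrary correlation the standard dependence-robust tests are strictly suboptimal. To see this, take $\Sigma=\mathbf 1\mathbf 1^T$ and $\nu=\delta_\tau$, so that $X_j=Z+\mu_j$ for one normal variable $Z$. About $p^{1-\beta}$ of the $p$-values equal $p^{-r+o(1)}$, and the rest equal $\pi(|Z|)$. The Bonferroni test is then powerless for $r<1$. The Simes and Cauchy combination tests are powerless for $r<\beta$. By contrast, $\varrho(\beta,1)<\beta$.

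*Table 1. The minimax boundary in three regimes.*

| $\beta$ | 0.6 | 0.7 | 0.8 | 0.9 |
|---|---|---|---|---|
| Weak dependence, $\varrho^*(\beta)$ | 0.100 | 0.200 | 0.306 | 0.468 |
| Plateau, $\varrho_B(\beta)$ | 0.135 | 0.205 | 0.306 | 0.468 |
| Arbitrary correlation, $\varrho(\beta,1)$ | 0.286 | 0.439 | 0.614 | 0.803 |

## 5. Sub-Gaussian data

Suppose now that $X$ is a vector of standardized sample means, and replace (C.1) by the following condition.

**(C.1′)** $W=n^{-1/2}\sum_{i=1}^nW^{(i)}$, where the $W^{(i)}$ are i.i.d., independent of $\mu$, and have mean zero and a covariance matrix $\Sigma$ with unit diagonal. Moreover $\max_jE\exp\{(W^{(1)}_j/K_0)^2\}\le2$ for a fixed $K_0\ge2$, and $(\log p)^{11}=o(n)$.

This condition places no restriction on the dependence among the coordinates.

**Theorem 4.** *Under (C.1′), the test that rejects when $\mathcal S(X)>L^{2/3}$ has size tending to zero, uniformly over the noise distribution. If also (C.2)–(C.3) hold and $r>\max\{\varrho(\beta,\kappa),\varrho_B(\beta)\}$, its power tends to one uniformly.*

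Gaussian data satisfy (C.1′), so the lower bound of Theorem 3 applies. For $\kappa\ge\kappa_0(\beta)$, and in particular under arbitrary dependence, $\varrho(\beta,\kappa)$ is therefore the minimax boundary for sub-Gaussian data among all tests based on the sample means.

## 6. Discussion

The thresholding tests of Zhong, Chen and Xu (2013) depend on the data only through the marginal sample means. For all tests of that kind, Theorem 3 settles the minimax boundary under unknown dependence for Gaussian data. Theorem 4 settles it for sub-Gaussian data outside the range $\kappa<\kappa_0(\beta)$, which we do not resolve. The lower bounds do not apply to procedures that use replicates or outside information to learn $\Sigma$.

The critical values in (3.1) were chosen for the asymptotic theory, and we make no claim about their accuracy at moderate $p$. A sharp finite-sample form of Theorem 1 would be valuable. The behavior on the boundary itself, and the boundary when all correlations are bounded by a prescribed constant, remain open.

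## Appendix: Technical details

Throughout, $p$ is large and $C$ denotes a constant that does not depend on $p$, $\Sigma$ or $\nu$. An event holds *with high probability* (w.h.p.) if its probability tends to one uniformly in $\Sigma$ and $\nu$.

We use Gaussian concentration in the following form [Ledoux (2001)]. If $F$ is a 1-Lipschitz function of a standard Gaussian vector and $q$ is a median of $F$, then $P(F\ge q+s)$ and $P(F\le q-s)$ are at most $e^{-s^2/2}$. The $k$th largest of the $|W_j|$, of the $W_j$ or of the $-W_j$ is such a function. Indeed, it is 1-Lipschitz in the maximum norm, and the rows of $\Sigma^{1/2}$ have unit length.

### Proof of Proposition 1

The function $f(x)=1\{|x|\ge t\}$ is even. Let $f_k$ be its coefficients in the orthonormal Hermite basis. Mehler's formula gives

$$\operatorname{Cov}\{f(W_j),f(W_l)\}=\sum_{k=2,4,\dots}f_k^2\,\Sigma_{jl}^k\le\Sigma_{jl}^2\,\pi(t).$$

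Summing over $j$ and $l$ proves the first claim. The second follows from $\operatorname{Cov}(W_j^2,W_l^2)=2\Sigma_{jl}^2$.

The inequality of Carbery and Wright (2001) states that $P\{|Q|\le\delta(EQ^2)^{1/2}\}\le C\delta^{1/2}$ for every nonzero polynomial $Q$ of degree at most two in independent standard normal variables, with $C$ absolute. Taking $Q=\|W\|^2-p$ proves the third claim. ∎

### Proof of Theorem 1

Let $q_k$ be a median of $|W|_{(k)}$, with $q_k=0$ for $k>p$. A union bound gives $q_k\le2\sqrt L$. We first show that

$$q_k^2-q_l^2\le2\log(l/k)+C\sqrt{L\log L}\qquad\text{for all }k\le l.\tag{A.1}$$

Put $m=\lceil4L\rceil$, $s=\sqrt{2\log(8m)}$, $x=q_k$ and $y=q_l+s$. If $x\le y+1$, then (A.1) is immediate. Suppose that $x>y+1$.

Let $B(t)$ be a $p$-dimensional Brownian motion with covariance $t\Sigma$, and let $t_i=i/m$. Define

$$A_i=\{j:|B_j(t_i)|>y\sqrt{t_i}\},\qquad i=1,\dots,m.$$

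Since $B(t_i)/\sqrt{t_i}$ has the law of $W$, concentration gives $P(|A_i|\ge l)\le e^{-s^2/2}=1/(8m)$. Also,

$$P\Bigl\{\max_{i,j}|B_j(t_i)-B_j(t_{i-1})|>1\Bigr\}\le2pm\,e^{-m/2}\le1/8 .$$

So with probability at least $3/4$, every $|A_i|$ is less than $l$ and every increment is at most one in absolute value.

On this event, consider any $j$ with $|B_j(1)|\ge x$. Then $j\in A_m$. At the first $i$ with $j\in A_i$, we have $|B_j(t_i)|\le y\sqrt{t_i}+1$. Since $x>y+1$, this forces $i<m$. The number of such $j$ is therefore at most

$$Z=\sum_{i=1}^{m-1}1\{|A_i|<l\}\sum_{j\in A_i}1\bigl\{|B_j(1)-B_j(t_i)|\ge x-1-y\sqrt{t_i}\bigr\}.$$

With probability at least $1/2$ there are at least $k$ such $j$. Hence $P(Z\ge k)\ge1/4$.

On the other hand, $B(1)-B(t_i)$ is independent of $A_i$, and

$$(x-1-y\sqrt t)^2-(1-t)\{(x-1)^2-y^2\}=\{(x-1)\sqrt t-y\}^2\ge0 .$$

The normal tail bound now gives

$$k/4\le EZ\le2ml\exp\bigl[-\{(x-1)^2-y^2\}/2\bigr].$$

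Thus $(q_k-1)^2-(q_l+s)^2\le2\log(8ml/k)$, which implies (A.1).

Next, there are at most $2L$ powers of two up to $p$. By concentration, with probability at least $1-4/L$,

$$\bigl||W|_{(k)}-q_k\bigr|\le2\sqrt{\log L}\qquad\text{for all powers of two }k.$$

Given $k\le l$, choose powers of two $k'\in(k/2,k]$ and $l'\in[l,2l)$. Then

$$|W|_{(k)}^2-|W|_{(l)}^2\le|W|_{(k')}^2-|W|_{(l')}^2\le q_{k'}^2-q_{l'}^2+C\sqrt{L\log L}.$$

The theorem follows from (A.1) and $l'/k'\le4l/k$. ∎

### Proof of Theorem 2

Theorem 1 gives $P\{\mathcal S(W)>L^{2/3}\}\le C/L$. By Proposition 1 and Chebyshev's inequality, outside an event of probability at most $\sqrt{2L}/L^2$,

$$T_W(t)-p\pi(t)\le L\|\Sigma\|_F\,\pi(t)^{1/2}\qquad\text{for all }t=1,\dots,\lfloor\sqrt{2L}\rfloor.$$

By Proposition 1 again, $|\|W\|^2-p|>\|\Sigma\|_F/L$ outside an event of probability at most $CL^{-1/2}$. Outside both events, $\mathcal H(W)\le L^2$. ∎

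### Proof of Theorem 3(i)

By Theorem 2, only the type II error needs to be bounded. For $y\ge0$, write

$$N_v(y)=T_v(y\sqrt{2L}),\qquad N^*(y)=\#\{j:\mu_j\ne0,\ |X_j|\ge y\sqrt{2L}\}\le N_X(y).$$

Let $\mathcal A=\{\mathcal S(X)\le L^{2/3}\}$.

**Lemma A.1.** *On $\mathcal A$, for all $0\le y\le x$,*

$$N_X(y)\,p^{y^2}\ge e^{-L^{2/3}}N_X(x)\,p^{x^2}.$$

*Proof.* We may assume that $k=N_X(x)\ge1$. Put $l=N_X(y)+1\le2N_X(y)$. Then $|X|_{(k)}\ge x\sqrt{2L}$ and $|X|_{(l)}\le y\sqrt{2L}$. Therefore $2L(x^2-y^2)\le2\log(l/k)+L^{2/3}$, and the claim follows. ∎

We need two properties of the noise.

**(W.1)** For fixed $y\in[0,u)\cup\{0\}$ and $\eta>0$, w.h.p. $N_W(y)\ge p^{1-y^2-\eta}$.

**(W.2)** There is a constant $C_0$ such that, w.h.p., for every $t\ge0$ with $T_W(t)\ge C_0$ and for both signs,

$$\#\{j:\pm W_j\ge t-L^{1/4}\}\ge T_W(t)/C_0 .$$

Property (W.1) is trivial for $y=0$. For $0<y<u$, we have $EN_W(y)=p^{1-y^2+o(1)}$. By Proposition 1 and (C.3), the variance divided by the squared mean is at most $p^{y^2-u^2+o(1)}\to0$. This proves (W.1).

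For (W.2), let $V_k^\pm$ be the $k$th largest of the $\pm W_j$. The variables $V_k^+$ and $V_k^-$ have the same law. By concentration, w.h.p. $|V_k^+-V_k^-|\le4\sqrt{\log L}$ for all powers of two $k\le p$. If $N=T_W(t)\ge4$, choose a power of two $k\in(N/4,N/2]$. One of $V_k^\pm$ is at least $t$, so both are at least $t-L^{1/4}$. This proves (W.2) with $C_0=4$.

**Lemma A.2.** *Fix $y\ge0$ and $\eta\in(0,a)$. Under (C.2) and (W.2), w.h.p.*

$$N_W(y)\ge p^{\beta+\eta}\quad\Longrightarrow\quad N^*(y+a-\eta)\ge\varepsilon N_W(y)/(4C_0).$$

*Proof.* One of the two signs has $\nu$-probability at least $1/2$, say the positive one. Condition on a value of $W$ that satisfies (W.2) and $N_W(y)\ge p^{\beta+\eta}$. At least $N_W(y)/C_0$ coordinates have $W_j\ge y\sqrt{2L}-L^{1/4}$. The number of these with $\mu_j\ge\tau$ is binomial, with mean at least $\varepsilon N_W(y)/(2C_0)\ge p^\eta/(2C_0)$. So w.h.p. it is at least half its mean. Each such coordinate has $X_j\ge(y+a-\eta)\sqrt{2L}$. ∎

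W.h.p. there are at most $2p^{1-\beta}$ signals. There are three cases.

*Case 1: $\kappa\le\beta$ and $r>\varrho_B(\beta)$.* Here $a+\sqrt{1-\beta}>1$. Choose $y<\sqrt{1-\beta}\le u$ and $\eta\in(0,a)$ such that $x=y+a-\eta>1$ and $1-y^2-\eta>\beta+\eta$. By (W.1) and Lemma A.2, w.h.p. $N_X(x)\ge1$. On $\mathcal A$, Lemma A.1 at the levels $0$ and $x$ would then give $p\ge p^{x^2-o(1)}$, which is false. Hence $P(\mathcal A)\to0$.

*Case 2: $\kappa>\beta$ and $r>\varrho(\beta,\kappa)$.* Here $\gamma_0>\beta$ and $r+2a\sqrt{\gamma_0-\beta}>\beta$. Choose $y_1\in(0,\sqrt{\gamma_0-\beta})$ with $r+2ay_1>\beta$. Since $\gamma_0-\beta<r+2au\le(a+u)^2$, we have $y_1<a+u$.

Now choose $y_0\in[0,u)\cup\{0\}$ close to $u$ and a small $\eta\in(0,a)$ such that, with $x_0=y_0+a-\eta$,

$$1-y_0^2-\eta>\beta+\eta,\qquad x_0>y_1,\tag{A.2}$$

$$1-\beta-y_0^2-\eta+x_0^2-y_1^2>\beta+2\eta,\tag{A.3}$$

$$(y_1+a-\eta)^2-y_1^2>\beta.\tag{A.4}$$

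This is possible because at $(y_0,\eta)=(u,0)$ the four inequalities read $\kappa>\beta$, $a+u>y_1$, $\gamma_0-y_1^2>\beta$ and $r+2ay_1>\beta$.

By (W.1), (A.2) and Lemma A.2, w.h.p.

$$N_X(x_0)\ge p^{1-\beta-y_0^2-\eta-o(1)}.$$

On $\mathcal A$, Lemma A.1 and (A.3) then give $N_X(y_1)\ge p^{\beta+2\eta}$. This is of larger order than the total number of signals, because $\beta>1/2$. Hence

$$N_W(y_1)\ge N_X(y_1)/2\ge p^{\beta+\eta}.$$

A second application of Lemma A.2 gives

$$N_X(y_1+a-\eta)\ge p^{-\beta}N_X(y_1)/(8C_0).$$

By (A.4), this contradicts Lemma A.1 at the levels $y_1$ and $y_1+a-\eta$. Hence $P(\mathcal A)\to0$.

*Case 3: $\kappa\le\beta$ and $\varrho^*(\beta)+\kappa/2<r\le\varrho_B(\beta)$.* Here $\beta<3/4$, $r>\beta-(1-\kappa)/2$ and $r<1/4<1-\beta\le u^2$. We can therefore choose a small $\eta\in(0,a)$ such that $x=2a-\eta<1$ satisfies

$$1-r-\eta>\beta+\eta,\qquad1-\beta-r-\eta>\max\{(1+\kappa-x^2)/2,\ 1-\beta-x^2\}.\tag{A.5}$$

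Let $t=\lfloor x\sqrt{2L}\rfloor$, so that $\pi(t)=p^{-x^2+o(1)}$. We have

$$T_X(t)-p\pi(t)\ge N^*(x)+\{T_W(t)-p\pi(t)\}-\#\{j:\mu_j\ne0,\ |W_j|\ge t\}.$$

W.h.p. the three terms on the right are bounded as follows.

- The first is at least $p^{1-\beta-r-\eta-o(1)}$, by (W.1) and Lemma A.2 with $y=a$.
- The second is at most $p^{(1+\kappa-x^2)/2+o(1)}$ in absolute value, by Proposition 1.
- The third is at most $p^{1-\beta-x^2+o(1)}$, by Markov's inequality.

By (A.5), the first term dominates.

On $\mathcal A$ we have $\max_j|X_j|\le2\sqrt L$, and w.h.p. $\max_j|W_j|\le2\sqrt L$. So, by Proposition 1, w.h.p. on $\mathcal A$,

$$\bigl|\|X\|^2-p\bigr|\le\bigl|\|W\|^2-p\bigr|+8Lp^{1-\beta}\le p^{(1+\kappa)/2+o(1)}.$$

By (A.5), $\mathcal H(X)$ then exceeds a fixed positive power of $p$. Hence $P\{\mathcal A,\ \mathcal H(X)\le L^2\}\to0$. ∎

### Proof of Theorem 3(ii)

For $\kappa=0$ we have $\Sigma=I_p$, and the claim is the known lower bound for $r<\varrho^*(\beta)$ [Ingster (1997); Donoho and Jin (2004)]. Let $\kappa>0$.

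We construct a prior on $\Sigma$ under which the coordinates form clusters of random sizes. We then show that adding the signals is almost the same as making an undetectable change in the cluster sizes. This step uses moment matching, a standard device in lower bounds [see, for example, Cai and Low (2011)].

**Step 1: An inequality between exponents.** For $\gamma\in(0,1]$ and $\eta\ge0$, define

$$h(x)=\min\{\gamma-x^2,\ (\gamma+\kappa-x^2)/2\},$$

$$D_\eta=\{(1,y):y\ge0,\ y^2\le1-\kappa+2\eta,\ 1-y^2\ge\beta-\eta\}\ \cup\ \{(\gamma,y):y\ge0,\ \gamma-y^2\ge\beta-\eta\}.$$

We claim that there are $\gamma\in(0,1]$ and $c_0>0$ such that, for all small $\eta$,

$$h(y+a)\ge\theta-y^2-\beta+c_0\qquad\text{for all }(\theta,y)\in D_\eta.\tag{A.6}$$

The sets $D_\eta$ are compact and decrease to $D_0$ as $\eta\downarrow0$. So it suffices to prove that $h(y+a)>\theta-y^2-\beta$ on $D_0$.

Suppose that $\kappa\le\beta$, and take $\gamma=1$. On $D_0$ we have $\theta=1$ and $y\le y_*=\sqrt{1-\beta}$. Since $r<\varrho_B(\beta)$, we have $a+y_*<1$. The first term of $h(y+a)$ exceeds $1-y^2-\beta$ by

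$$\beta-r-2ay\ge1-(a+y_*)^2>0 .$$

The second term exceeds it by

$$\beta-(1-\kappa)/2-r+(y-a)^2/2 .$$

If $\beta\le3/4$, this is positive because $r<\varrho^*(\beta)+\kappa/2$. If $\beta>3/4$ and $a\le y_*$, it is positive because $r\le1-\beta<\beta-1/2$. If $\beta>3/4$ and $a>y_*$, it is at least

$$\beta-1/2-r+(a-y_*)^2/2=\{1-(a+y_*)^2\}/2>0 .$$

Suppose next that $\kappa>\beta$, so that $r+2a\sqrt{(\gamma_0-\beta)_+}<\beta$. Then $\gamma_0<1$. Otherwise we would have $r+2au\ge\beta$ and $\gamma_0-\beta\ge1-\beta>u^2$, contradicting the preceding inequality. Choose $\gamma\in(\gamma_0,1)$ such that

$$r+2a\sqrt{(\gamma-\beta)_+}<\beta .$$

The first term of $h(y+a)$ exceeds $\theta-y^2-\beta$ by $\gamma-\theta+\beta-r-2ay$. For $\theta=1$ and $y\le u$, this is at least $\gamma-\gamma_0>0$. For $\theta=\gamma$ and $y^2\le\gamma-\beta$, it is positive by the choice of $\gamma$. The second term of $h(x)$ is the smaller one only when $x^2<\gamma-\kappa$. In that case it exceeds $\kappa>1/2>\theta-y^2-\beta$. This proves (A.6).

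Fix $\eta\in(0,\min\{\kappa,c_0/10,1/10\})$ for which (A.6) holds, and put $\sigma^2=\eta/4$. Constants $C$ may now depend on $\eta$.

**Step 2: The prior.** Let

$$\mathcal B=\{b\in\eta\mathbb Z:\max(\eta,\gamma-\kappa+\eta)\le b\le2\}.$$

There are finitely many types of clusters, each indexed by a pair $(\theta,b)$. The *main* type is $(1,1-\kappa+\eta)$, and the *auxiliary* types are $(\gamma,b)$ for $b\in\mathcal B$. A type $(\theta,b)$ has $K=\lceil p^b\rceil$ clusters. Each such cluster $c$ has nominal weight $\bar w_c=p^\theta/K\le p^{\kappa-\eta}$. The actual weights are

$$w=\bar w+\Lambda\xi,\qquad\Lambda=\operatorname{diag}(\bar w_c/L),\qquad\xi\sim N(0,I).$$

There are $O(p^2)$ clusters, so w.h.p. $w$ lies in

$$\mathcal W=\{w:|w_c-\bar w_c|\le\bar w_c/2\text{ for all }c\}.$$

On $\mathcal W$ we have $p/2\le\sum_cw_c\le Cp$.

Given $w$, assign the coordinates $j$ independently to clusters $c(j)$, with probabilities proportional to $w$. If $w\notin\mathcal W$, use $\bar w$ instead. Independently of this, draw centers $z_c\sim N(0,1-\sigma^2)$ and variables $e_j\sim N(0,1)$, all mutually independent. Set

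$$W_j=z_{c(j)}+\sigma e_j .$$

Given the assignment, $W\sim N(0,\Sigma)$ for a block matrix $\Sigma$ with within-block correlation $1-\sigma^2$. This defines a prior $\Pi$ on $\Sigma$. Given $w$, each block size is binomial with mean at most $3p^{\kappa-\eta}$. By Chernoff's bound, w.h.p. all blocks have size at most $p^\kappa$, which implies (C.3).

Let $Q_0$ and $Q_1$ be the $\Pi$-mixtures of $P_{0,\Sigma}$ and $P_{\delta_\tau,\Sigma}$. It suffices to prove that $\mathrm{TV}(Q_0,Q_1)\to0$.

Write $\phi_\sigma$ for the $N(0,\sigma^2)$ density and $\varepsilon'=\varepsilon/(1-\varepsilon)$. Given $z$ and $w\in\mathcal W$, the $X_j$ are i.i.d. Their density under $Q_0$ and under $Q_1$ is proportional, respectively, to

$$F_w=\sum_cw_c\,\phi_\sigma(\cdot-z_c)\qquad\text{and}\qquad G_w=F_w+\varepsilon'\sum_cw_c\,\phi_\sigma(\cdot-z_c-\tau).$$

**Step 3: Typical centers.** Put $y_c=|z_c|/\sqrt{2L}$, so that $p^{y_c^2}=e^{z_c^2/2}$. This variable has mean $1/\sigma$. By Markov's inequality, w.h.p. every type satisfies

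$$\sum_{c\text{ of type }(\theta,b)}\bar w_c\,p^{y_c^2-\theta}=\frac1K\sum_{c\text{ of type }(\theta,b)}e^{z_c^2/2}\le L.\tag{A.7}$$

Divide the real line into cells $J=[i\delta,(i+1)\delta)$ of length $\delta=p^{-\eta}$, and let $x_J=\sup_{t\in J}|t|/\sqrt{2L}$. Suppose that $b\in\mathcal B$ and $x_J^2\le b-3\eta$. Then $x_J^2/(1-\sigma^2)\le x_J^2+\eta$. So the expected number of centers of the auxiliary type $(\gamma,b)$ in $J$ is at least $p^{b-x_J^2-2\eta}/3\ge p^\eta/3$. By Chernoff's bound and a union bound, w.h.p., for all such $b$ and $J$,

$$J\text{ contains at least }p^{b-x_J^2-2\eta}/6\text{ centers of type }(\gamma,b).\tag{A.8}$$

Fix centers $z$ satisfying (A.7) and (A.8). All the following bounds are uniform in such $z$.

Call a cluster $c$ of type $(\theta,b)$ *active* if $\theta-y_c^2\ge\beta-\eta$. By (A.7), the inactive clusters have total nominal weight at most $CLp^{\beta-\eta}$. Also by (A.7), each cluster of the main type has $p^{y_c^2}\le LK$, and hence $y_c^2\le1-\kappa+2\eta$. Thus $(\theta,y_c)\in D_\eta$ for every active cluster.

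**Step 4: Expressing a shifted cluster through other clusters.** Let $c$ be active. Put $v=z_c+\tau$ and $x=y_c+a$, so that $|v|\le x\sqrt{2L}$. By (A.6), $h(x)\ge c_0-\eta>0$, and so $x<1$. Let $b'$ be the smallest element of $\mathcal B$ with $b'\ge x^2+4\eta$. It exists and satisfies

$$b'\le\max(x^2,\gamma-\kappa)+5\eta.\tag{A.9}$$

Let $d=\lceil1/\eta\rceil$. Let $J_0$ be the cell containing $v$, and put $J_i=J_0+2i\delta$ for $i=1,\dots,d$. Then $x_{J_i}^2\le x^2+\eta\le b'-3\eta$. By (A.8), the number $n_i$ of centers of type $(\gamma,b')$ in $J_i$ satisfies

$$n_i\ge p^{b'-x^2-3\eta}/6 .$$

Choose one such center $t_i$ from each $J_i$, and form the Lagrange coefficients

$$\ell_i=\prod_{k\ne i}\frac{v-t_k}{t_i-t_k},\qquad i=0,\dots,d.$$

The nodes are at least $\delta$ apart and lie within $(2d+1)\delta$ of $v$, so $|\ell_i|\le(2d+1)^d$. Moreover, $\sum_i\ell_i(t_i-v)^k=1\{k=0\}$ for $0\le k\le d$. Expanding each $\phi_\sigma(\cdot-t_i)$ about $v$ to order $d$ in $L^1$ gives

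$$\Bigl\|\phi_\sigma(\cdot-v)-\sum_i\ell_i\,\phi_\sigma(\cdot-t_i)\Bigr\|_1\le C\delta^{d+1}\le C/p .$$

Average this approximation over all choices of $(t_0,\dots,t_d)$. We obtain a vector $\lambda^c$, indexed by clusters, such that

$$\Bigl\|\phi_\sigma(\cdot-z_c-\tau)-\sum_{c'}\lambda^c_{c'}\,\phi_\sigma(\cdot-z_{c'})\Bigr\|_1\le C/p.\tag{A.10}$$

It is supported on the clusters of type $(\gamma,b')$ with centers in $\bigcup_iJ_i$, and $|\lambda^c_{c'}|\le C/n_i$ when $z_{c'}\in J_i$. Hence $\|\lambda^c\|_2\le Cp^{-(b'-x^2-3\eta)/2}$.

On this support, the diagonal entries of $\Lambda$ are at least $p^{\gamma-b'}/(2L)$. Using (A.9), we get

$$\|\Lambda^{-1}\lambda^c\|_2\le CL\,p^{-\gamma+(b'+x^2)/2+3\eta/2}\le CL\,p^{-h(x)+4\eta}.\tag{A.11}$$

**Step 5: Changing the weights.** Let $A$ be the matrix whose column $A_c$ equals $\varepsilon'\lambda^c$ for active $c$ and is zero otherwise. It depends only on $z$. Put $w'=(I+A)w$. For $w\in\mathcal W$, (A.10) and the bound on the inactive weight give

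$$\|F_{w'}-G_w\|_1\le C\varepsilon'(Lp^{\beta-\eta}+1)=o(1).$$

Suppose that $w'\in\mathcal W$ as well. Since $\int G_w\ge p/2$, the normalized versions of $F_{w'}$ and $G_w$ differ by $o(1/p)$ in $L^1$. Taking $p$-fold products yields

$$\mathrm{TV}\{Q_1(\cdot\mid w,z),\ Q_0(\cdot\mid w',z)\}=o(1).\tag{A.12}$$

It remains to compare the laws of $w'$ and $w$ given $z$. We have

$$w'=\bar w+\Lambda\{\zeta+(I+\Gamma)\xi\},\qquad\zeta=\Lambda^{-1}A\bar w,\qquad\Gamma=\Lambda^{-1}A\Lambda .$$

By the triangle inequality, both $\|\zeta\|_2$ and $\|\Gamma\|_F$ are at most $\sum_c\bar w_c\|\Lambda^{-1}A_c\|_2$. Let $\theta_c$ be the first index of the type of $c$. Applying (A.11), (A.6) and (A.7) in turn gives

$$\sum_c\bar w_c\|\Lambda^{-1}A_c\|_2\le CL\,p^{4\eta-c_0}\sum_{c\text{ active}}\bar w_c\,p^{y_c^2-\theta_c}\le CL^2p^{4\eta-c_0}\to0 .$$

The Kullback–Leibler divergence of the law of $\zeta+(I+\Gamma)\xi$ from $N(0,I)$ is

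$$\tfrac12\|\zeta\|_2^2+\tfrac12\|\Gamma\|_F^2+\operatorname{tr}\Gamma-\log\det(I+\Gamma)\le\tfrac12\|\zeta\|_2^2+\tfrac32\|\Gamma\|_F^2\to0 .$$

Here we used $|\omega-\log(1+\omega)|\le|\omega|^2$ for complex $|\omega|\le1/2$, and the fact that the squared moduli of the eigenvalues of $\Gamma$ sum to at most $\|\Gamma\|_F^2$.

By Pinsker's inequality, the laws of $w'$ and $w$ given $z$ are within $o(1)$ in total variation. In particular, $w'\in\mathcal W$ w.h.p. Averaging (A.12) over $w$ therefore gives

$$\mathrm{TV}\{Q_1(\cdot\mid z),\ Q_0(\cdot\mid z)\}=o(1).$$

Averaging over $z$ shows that $\mathrm{TV}(Q_0,Q_1)\to0$. ∎

### Proof of Theorem 4

We use Lindeberg's method with a smooth logarithmic count, in the spirit of the smooth maximum used by Chernozhukov, Chetverikov and Kato (2013).

Let $G\sim N(0,\Sigma)$. Let $U_v(t)$ denote any one of the counts $\#\{j:v_j\ge t\}$, $\#\{j:-v_j\ge t\}$ and $T_v(t)$. We claim that, for all $t$ and all real $k\ge1$,

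$$P\{U_W(t)\ge k\}\le P\{U_G(t-2)\ge k/8\}+\Delta,\qquad\Delta=CL^{9/2}n^{-1/2}=o(1/L),\tag{A.13}$$

and that the same holds with $W$ and $G$ interchanged.

For the count $T_v(t)$, the claim is trivial when $t\le2$. When $t>2$, this count is the one-sided count of the vector $(v,-v)$. So it suffices to treat $\#\{j:v_j\ge t\}$ in dimension at most $2p$.

Let $f(x)=1/(1+e^{-x})$ and $F(v)=\log\sum_jf\{L(v_j-t)\}$. If $U_v(t)\ge k$, then $e^{F(v)}\ge k/2$. If $e^{F(v)}\ge k/4$, then $U_v(t-2)\ge k/4-2/p\ge k/8$. Choose a smooth $g$, with its first three derivatives bounded by an absolute constant, such that

$$1\{x\ge\log(k/2)\}\le g(x)\le1\{x\ge\log(k/4)\}.$$

The first three derivatives of $f$ are bounded in absolute value by $Cf$. Hence the third derivative of $g\circ F$ in a direction $v'$ is bounded by $CL^3\|v'\|_\infty^3$. Replace the $W^{(i)}$ one at a time by independent copies of $G$. The first two moments agree, so

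$$|Eg(F(W))-Eg(F(G))|\le CL^3n^{-1/2}\bigl(E\|W^{(1)}\|_\infty^3+E\|G\|_\infty^3\bigr)\le CL^{9/2}n^{-1/2}.$$

This proves (A.13).

Let $V_k(v)$ be the $k$th largest of the $v_j$, of the $-v_j$ or of the $|v_j|$, and let $q_k$ be a median of $V_k(G)$. Put $s=2\sqrt{\log L}+2$. Combine (A.13) with Gaussian concentration and a union bound. W.h.p., for all powers of two $k\le p$,

$$q_{8k}-s\le V_k(W)\le q_{\lceil k/8\rceil}+s.\tag{A.14}$$

When $8k>p$, the lower bound is asserted only for absolute values, with $q_{8k}=0$.

Together with (A.1), this gives $\mathcal S(W)\le C\sqrt{L\log L}$ w.h.p., exactly as in the last step of the proof of Theorem 1. The claim about the size follows.

Property (W.1) for $W$ follows from (A.13) and from (W.1) for $G$ at a slightly higher level $y$. To check (W.2), suppose that $N=T_W(t)\ge256$, and choose a power of two $k\in(N/4,N/2]$. For one of the two signs, $V_k(W)\ge t$. The medians $q_k$ are the same for both signs. By (A.14), $q_{k/8}\ge t-s$, and then $V_{k/64}(W)\ge t-2s$ for both signs. Thus (W.2) holds with $C_0=256$.

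Cases 1 and 2 in the proof of Theorem 3(i) use only (C.2), (W.1), (W.2) and the independence of $\mu$ and $W$. They cover all $r>\max\{\varrho(\beta,\kappa),\varrho_B(\beta)\}$, which proves the claim about the power. ∎
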